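# Sobolev stability forces a Hamiltonian structure for semilinear Klein–Gordon equations on tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study small solutions of $u_{tt}-\Delta u+mu=f(u,u_t,\nabla u)$ on $\mathbb T^d$, $d\ge2$, where $f$ is an arbitrary analytic function vanishing to second order. For almost every mass, we prove that data of size $\epsilon$ in a high Sobolev norm stay of size $2\epsilon$ for all polynomial times if and only if $f=g(u)(u_t^2-|\nabla u|^2)+h(u)$. In that case a change of unknown makes the equation Hamiltonian. Reversibility therefore cannot replace the Hamiltonian structure in dimension two or more.

For reversible $f$ we determine the exact order of the stability time from the Taylor series of $f$. We also show that, a logarithmic factor later, any norm above the energy level can exceed any power of $1/\epsilon$.

**Contents.** 1. Introduction. 2. Setting of the problem. 3. Statement of the results and applications. 4. Proof of the instability theorem. 5. Proof of the stability theorem. 6. Appendix: proof of three technical lemmas.

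## 1 Introduction

On a compact manifold linear waves do not decay, so long time bounds for small nonlinear waves must come from the structure of the equation. The model statement is that, for every $r$, every large $s$ and every small $\epsilon$,
$$\|u[0]\|_s=\epsilon\quad\Longrightarrow\quad\|u[t]\|_s\le2\epsilon\ \text{ for }|t|\le\epsilon^{-r},\tag{S}$$
where $\|\cdot\|_s$ is a Sobolev norm. For Hamiltonian equations, Birkhoff normal forms give such bounds in dimension one [Ba, BG], on Zoll manifolds [BDGS], and for Schrödinger type equations on tori [BG, BFM]. For the Klein–Gordon equation on $\mathbb T^d$, Bernier, Faou and Grébert [BFG] proved a version with loss of derivatives: a low norm stays small if the data are small in a much higher one. That version now holds on all closed manifolds [BBGI] and on two and three dimensional manifolds with boundary [SLD].

Faou and Grébert [FG] showed that reversibility can take the place of the Hamiltonian structure. They construct almost invariant modified Sobolev norms under a strong non resonance condition. Reversibility plays the same role for radial Klein–Gordon equations [DS2] and for water waves on the circle [BD]. The strong condition fails for
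$$u_{tt}-\Delta u+mu=f(u,u_t,\nabla u),\qquad x\in\mathbb T^d,\quad d\ge2.\tag{1.1}$$
For general $f$, the solutions of (1.1) are known to stay small for a time of order $\epsilon^{-2}$ [DS1]; see also [De] for lifespan bounds and for examples of optimality. This leaves open which structure (S) actually requires.

We answer this question for (1.1): **(S) holds if and only if the equation is variational.** For reversible equations we find the stability time. If the first non variational term of $f$ has degree $p+1$, this time is of exact order $\epsilon^{-\max(p,2)}$. Beyond it, even the version of (S) with loss of derivatives fails. We do not know of an earlier converse theorem of this kind.

The mechanism is as follows. The interaction of a few plane waves creates patterns that travel more slowly than light. When $d\ge2$, an oblique light ray can keep pace with such a pattern. A short wave carried by this ray sees a constant damping coefficient, of either sign. An algebraic argument shows that these coefficients all vanish only for variational $f$.

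Several ingredients are classical. Amplitude transport along rays comes from geometric optics and the theory of damped waves [RT]. The passage from linear to nonlinear instability is in the spirit of [GS]. The drift of actions in non reversible derivative wave equations appears in [BBP]. For the sufficiency part we need a bound without loss of derivatives that tolerates a non Hamiltonian remainder. We prove it by combining a normal form with Nekhoroshev's geometry of resonances [Ne] and a quadratic Diophantine condition like those of [Bo, BB]. The use of frequency clusters follows [BFM].

Our instability results concern the growth of norms. We do not claim that the solutions blow up.

## 2 Setting of the problem

### 2.1 Phase space

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $m>0$, $\omega_\xi=(|\xi|^2+m)^{1/2}$ and $\Lambda=(m-\Delta)^{1/2}$. For real $u$ put $z=\frac12(\Lambda u-iu_t)=\sum z_\xi e^{i\xi\cdot x}$. Then
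$$u=\Lambda^{-1}(z+\bar z),\qquad u_t=i(z-\bar z),\qquad\dot z=i\Lambda z-\tfrac i2f.\tag{2.1}$$
With the normalized measure on $\mathbb T^d$, we set
$$\|u[t]\|_s^2=\|\Lambda^su\|_{L^2}^2+\|\Lambda^{s-1}u_t\|_{L^2}^2=4\sum\omega_\xi^{2s-2}|z_\xi|^2,\qquad\|z\|=\sum|z_\xi|.$$
The second norm is that of the Wiener algebra $\ell^1$.

### 2.2 Hypotheses

We always assume that $f(u,v,w)$ is real analytic near $0\in\mathbb R\times\mathbb R\times\mathbb R^d$ and vanishes there to order two. Then $z\mapsto f$ is analytic near $0$ in $\ell^1$, and in $H^{s-1}$ for $s>d/2+1$. By Moser's inequalities, a smooth solution can be continued as long as $\|z\|$ stays small.

We call $f$ **reversible** if $f(u,-v,-w)=f(u,v,w)$. This says that the Taylor coefficients of $f$ in the variables $z_\xi,\bar z_\xi$ are real, which is the structural hypothesis of [FG].

Let $\mathcal M$ be the set of $m>0$ with the following property. For each $n$ there are $c,a>0$ such that $|P(m)|\ge cH^{-a}$ for every nonzero integer polynomial $P$ of degree at most $n$ and height $H$. These are Mahler's $S$- and $T$-numbers. The set $\mathcal M$ has full measure and contains $e$ and $\pi$ [Bu].

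Let $m$ be transcendental and let $A_1,\dots,A_n\ge0$ be distinct integers. The $A_j+m$ are distinct primes of $\overline{\mathbb Q}[m]$, so
$$\text{the }2^n\text{ products }\prod_{j\in J}\sqrt{A_j+m}\ \text{ are linearly independent over }\overline{\mathbb Q}(m).\tag{2.2}$$

**Lemma 2.1.** *Let $m\in\mathcal M$ and $n\ge1$. There is $a>0$ such that the following holds for all $L\ge2$. If $x$ is the value at $(\sqrt{A_j+m})_{j\le n}$ of an integer polynomial of degree at most $2$ and height at most $L$, with integers $0\le A_j\le L$, then $x=0$ or $|x|\ge L^{-a}$.*

**Proof.** We may take the $A_j$ distinct. If $x\ne0$, then by (2.2) none of the $2^n$ numbers obtained by changing the signs of the roots vanishes. Their product is an integer polynomial in $m$ of bounded degree and of height at most $L^C$. Each factor is at most $L^C$ in modulus, and the claim follows. ∎

### 2.3 The Hamiltonian case

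Put $Q=v^2-|w|^2$, and let $f^{(n)}$ be the homogeneous part of $f$ of degree $n$. We call $f^{(n)}$ **variational** if it is a linear combination of $u^n$ and $u^{n-2}Q$. Define $p\in\{1,2,\dots,\infty\}$ by letting $f^{(p+1)}$ be the first non variational term, and put
$$p_*=\max(p,2).$$

Thus $p=\infty$ means $f=g(u)Q+h(u)$. In this case let $\chi$ solve $\chi''=-g\chi'$ with $\chi(0)=0$, $\chi'(0)=1$. Then (1.1) is the Euler–Lagrange equation of $\frac12\chi'(u)^2Q-W(u)$, where $W'=\chi'^2(mu-h)$.

In general, fix an integer $r\le p$. Let $g(u)Q+h(u)$ be the Taylor polynomial of $f$ of degree $r$, and define $\chi$ as above. The new unknown $\tilde u=\chi(u)$ satisfies
$$\tilde u_{tt}-\Delta\tilde u+m\tilde u=\chi'(u)(f-gQ)+m\big(\chi(u)-u\chi'(u)\big).$$
This change preserves reversibility, and it preserves $f^{(r+1)}$ up to a multiple of $u^{r+1}$. By Moser's inequalities it multiplies each norm $\|u[t]\|_s$, $s\ge1$, by $1+O(\|z\|)$. We may therefore assume in the proofs that
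$$f=h(u)+O\big(|(u,v,w)|^{r+1}\big),\qquad h\text{ a polynomial}.\tag{2.3}$$

## 3 Statement of the results and applications

### 3.1 Main results

We say that (1.1) is **stable to all orders** if for every $r$ there is $s_0$ such that, for every $s\ge s_0$, (S) holds for all sufficiently small $\epsilon$.

**Theorem 3.1.** *Let $d\ge2$ and $m\in\mathcal M$. Equation (1.1) is stable to all orders if and only if*
$$f=g(u)\big(u_t^2-|\nabla u|^2\big)+h(u).$$

This follows at once from the next two theorems.

**Theorem 3.2 (instability).** *Let $d\ge2$, let $m$ be transcendental, and let $p<\infty$.*

*(i) There is $r$ with the following property. For every $K$ and every $s\ge s_1(K)$, there are arbitrarily small smooth data whose solution satisfies $\|u[t]\|_s\ge K\|u[0]\|_s$ at some time $|t|\le\|u[0]\|_s^{-r}$.*

*(ii) Let $f$ be reversible, and let $s\ge2$, $\sigma>1$, $K>0$. There are $c,C>0$ such that, for every small $\epsilon$, there is a smooth solution on an interval $[0,T]$ with*
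$$c\,\epsilon^{-p_*}\log\tfrac1\epsilon\le T\le C\epsilon^{-p_*}\log\tfrac1\epsilon$$
*and*
$$\|u[0]\|_s\le\epsilon,\qquad\|u[t]\|_s\ge c\,\epsilon\exp(c\,\epsilon^{p_*}t)\ \text{ on }[0,T],\qquad\|u[T]\|_\sigma\ge\epsilon^{-K}.$$

**Theorem 3.3 (stability).** *Let $m\in\mathcal M$ and let $r$ be an integer with $2\le r\le p_*$. For every $s\ge s_0(r)$ there are $c,\epsilon_0>0$ with the following property. If $\|u[0]\|_s=\epsilon\le\epsilon_0$, the solution exists and satisfies $\|u[t]\|_s\le2\epsilon$ for $|t|\le c\epsilon^{-r}$.*

The proofs are given in Sections 4 and 5. Together the two theorems determine the stability time.

**Corollary 3.4.** *Let $d\ge2$ and $m\in\mathcal M$. Let $f$ be reversible with $p<\infty$, let $s$ be large, and let $K\ge2$. Denote by $T(\epsilon)$ the supremum of the times up to which all solutions with $\|u[0]\|_s\le\epsilon$ exist and satisfy $\|u[t]\|_s\le K\epsilon$. Then, for small $\epsilon$,*
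$$c\,\epsilon^{-p_*}\le T(\epsilon)\le C\epsilon^{-p_*}.$$

**Proof.** The lower bound is Theorem 3.3 with $r=p_*$. The solution of Theorem 3.2(ii) leaves the ball of radius $K\epsilon$ before the time $C\epsilon^{-p_*}$, which lies in $[0,T]$ for small $\epsilon$. ∎

### 3.2 Examples

**Quadratic nonlinearities.** The equation
$$u_{tt}-\Delta u+mu=u_t^2-b|\nabla u|^2$$
is reversible for every real $b$. For $m\in\mathcal M$, it is stable to all orders if $b=1$. If $b\ne1$, its stability time is of exact order $\epsilon^{-2}$, so the time of [DS1] is optimal as a stability time. Moreover, data of size $\epsilon$ in any $H^s$ can then reach size $1$ in $H^2\times H^1$ by the time $C\epsilon^{-2}\log(1/\epsilon)$. The conclusions of [BFG, BBGI] thus do not extend to reversible equations.

**Reversible perturbations of a Hamiltonian equation.** For $f=-u^3+u^{p-1}u_t^2$ with $p\ge2$, the stability time is of exact order $\epsilon^{-p}$. Every integer exponent $p\ge2$ therefore occurs.

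## 4 Proof of the instability theorem

In this section $m$ is transcendental, $p<\infty$, and (2.3) holds with $r=p$.

### 4.1 Planar waves

For $\mathbf e\in\mathbb Z^d\setminus\{0\}$ put $\hat{\mathbf e}=\mathbf e/|\mathbf e|$ and $F(u,v,w)=f(u,v,w\hat{\mathbf e})$, where now $w\in\mathbb R$. We fix $\mathbf e$ such that $F^{(p+1)}$ is not a combination of $u^{p+1}$ and $u^{p-1}(v^2-w^2)$. Such an $\mathbf e$ exists. Otherwise the two coefficients, which can be read at $w=0$, would not depend on $\mathbf e$, and $f^{(p+1)}$ would be variational by density of the rational directions.

A *planar* function has its spectrum in $\mathbb Z\mathbf e$. It is a sum of modes $e^{iky}$, with $y=\hat{\mathbf e}\cdot x$ and $k\in\Gamma_0=|\mathbf e|\mathbb Z$. Planar solutions satisfy $u_{tt}-u_{yy}+mu=F(u,u_t,u_y)$. We write $\omega_k=\sqrt{k^2+m}$.

Let $S=\{k_1,\dots,k_n\}$ be a set of distinct positive elements of $\Gamma_0$. Put $\mathbf k=(k_j)$ and $\boldsymbol\omega=(\omega_{k_j})$, and define $\tau_j$ by $\omega_{k_j}\pm k_j=\sqrt m\,\tau_j^{\pm1}$. We shall use the following elementary fact.

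**(G)** Given a nonzero rational function of $\tau_1,\dots,\tau_n$, one can choose $S$ so that it does not vanish, with each $k_j$ as large as we wish compared with those chosen before it, in any prescribed order.

Introduce formal variables $b_k,\bar b_k$ for $k\in\Gamma_0$. Those with $k\notin S$ are called *normal*. Put $I_j=b_{k_j}\bar b_{k_j}$ and fix $R\ge2$. A monomial is *admissible* if it has degree at most $R$ and contains at most one normal variable. It is *resonant* if it is $I^\gamma b_k$ or $I^\gamma\bar b_k$. The proof of the next lemma is postponed to the Appendix.

**Lemma 4.1.** *There are unique polynomials $\beta_k(I)$, of degree less than $R/2$ and without constant term, and a unique real expression*
$$U=\sum_k\omega_k^{-1}(b_k+\bar b_k)+(\text{non resonant admissible monomials})$$
*with the following property. Let $D_t,D_y$ be the derivations commuting with conjugation such that*
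$$D_tb_k=(i\omega_k+\beta_k(I))b_k,\qquad D_yb_k=ikb_k.$$
*Then $(D_t^2-D_y^2+m)U-F(U,D_tU,D_yU)$ contains no admissible monomial. Moreover:*

*(a) The coefficients of $\beta_k$ and of $(D_t^2-D_y^2+m)U$ are uniformly bounded. The coefficient in $U$ of a monomial containing $b_k$ or $\bar b_k$ is $O(1/\omega_k)$.*

*(b) The coefficients of $\beta_{k_j}$ are rational functions of $\tau_1,\dots,\tau_n$, independent of $S$ and $R$. For $k\notin S$, $\beta_k$ is obtained from the polynomial $\beta_{k_{n+1}}$ for $n+1$ waves by setting $I_{n+1}=0$ and then $k_{n+1}=k$.*

*(c) If $f$ is reversible, $U$ has real coefficients and the $\beta_k$ have imaginary coefficients.*

For $a\in\ell^1(\Gamma_0)$, substitute $b_k=a_ke^{iky}$ and set $Z(a)=\frac12(\Lambda U-iD_tU)$. By (a), $Z$ is a polynomial map on $\ell^1$ with $Z(a)=\sum a_ke^{iky}+O(\|a\|^2)$. Hence it is a local diffeomorphism. Each monomial shifts the modulus of a frequency by a bounded amount, so $Z$ and $Z^{-1}$ also preserve $\ell^1$ with the weight $\omega_k$.

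Write $\zeta=(a_k)_{k\notin S}$. By Lemma 4.1, the flow of $\dot a_k=(i\omega_k+\beta_k(I))a_k$ yields solutions of the planar equation up to an error $O(\|\zeta\|^2+\|a\|^{R+1})$ in $\ell^1$. Consequently, if $z=Z(a)$ is a small smooth solution of the planar equation with an additional real source $G$, then
$$\dot a_k=(i\omega_k+\beta_k(I))a_k+E_k,\qquad\|E\|\le C\big(\|\zeta\|^2+\|a\|^{R+1}+\|G\|\big).\tag{4.1}$$

We say that there is **no drift** if the rational coefficients of $\operatorname{Re}\beta_{k_j}$ vanish identically for all $n$, $j$ and $R$. By (b), we then have $\operatorname{Re}\beta_k=0$ for all $k$. By (c), reversible equations have no drift.

### 4.2 The case of drift

Suppose there is drift. We prove Theorem 3.2(i).

Let $q$ be the lowest degree in $b$ at which some $\operatorname{Re}\beta_{k_j}$ does not vanish identically, and fix $n$ for which this happens. By (a) and (b), $|\operatorname{Re}\beta_k(I)|\le C|I|^{q/2}$ for all $k\in\Gamma_0$. Let $\rho_j(I)=\sum_\gamma\rho_{j,\gamma}I^\gamma$ be the part of degree $q$ of $\operatorname{Re}\beta_{k_j}$.

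Choose positive integers $\nu_1,\dots,\nu_n$ such that the numbers $\nu\cdot\gamma$, $|\gamma|=q/2$, are distinct. Among the $\gamma$ for which some $\rho_{j,\gamma}$ is a nonzero rational function, take the one with $\nu\cdot\gamma$ minimal, and let $j_0$ be such an index $j$. By (G), choose $S$ with largest element $k_{j_0}$ and with $\rho_{j_0,\gamma}\ne0$. Consider the system
$$J_j'=2J_j\rho_j(J).\tag{4.2}$$
Put $J_j=\eta^{\nu_j}X_j$ and rescale time by $\eta^{\nu\cdot\gamma}$. As $\eta\to0$, (4.2) converges to $X_j'=2\rho_{j,\gamma}X_jX^\gamma$. The orbit of this system through $(1,\dots,1)$ is the whole curve $X_j=\exp(\rho_{j,\gamma}\vartheta)$, $\vartheta\in\mathbb R$. So for every $K$ there are a positive solution of (4.2) and a time $t_1$, of either sign, with $J_{j_0}(t_1)\ge8K^2J_{j_0}(0)$.

Take $R=2q+3$ and the planar datum given by $a_{k_j}(0)=\epsilon\sqrt{J_j(0)}$, $\zeta(0)=0$. Consider times between $0$ and $t_1\epsilon^{-q}$. As long as $\|a\|=O(\epsilon)$ and $\|\zeta\|\le\epsilon^{q+2}$, we have $\|E\|\le C\epsilon^{2q+4}$. Gronwall's lemma then gives $\|\zeta\|\le C\epsilon^{q+4}$. In the time variable $\epsilon^qt$, the vector $\epsilon^{-2}I$ solves (4.2) up to $O(\epsilon)$. By continuity these bounds hold on the whole interval, and $\epsilon^{-2}I(t_1\epsilon^{-q})\to J(t_1)$.

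The datum is a trigonometric polynomial of bounded degree. So for fixed $s$,
$$\|u[0]\|_s^2=(4+o(1))\epsilon^2\sum_j\omega_{k_j}^{2s-2}J_j(0),\qquad\|u[t_1\epsilon^{-q}]\|_s^2\ge(4+o(1))\epsilon^2\omega_{k_{j_0}}^{2s-2}J_{j_0}(t_1).$$
For $s\ge s_1(K)$, the sum is at most twice its term $j_0$. This proves (i) with $r=q+1$.

### 4.3 Amplification along rays

From now on there is no drift. We take $n=p_*$ and $R\ge n$. Let $a^0(t)$ be given by $\zeta=0$ and $a^0_{k_j}=\epsilon e^{i\tilde\omega_jt}$, where
$$\tilde\omega_j=\omega_{k_j}+\operatorname{Im}\beta_{k_j}(\epsilon^2,\dots,\epsilon^2)=\omega_{k_j}+O(\epsilon^2).$$
Let $U^0(t,y)$ be the corresponding value of $U$. It is a trigonometric polynomial in $\varphi=\tilde{\boldsymbol\omega}t+\mathbf ky$.

For a unit vector $\theta\in\mathbb R^d$, write $\theta_1=\theta\cdot\hat{\mathbf e}$ and define
$$\alpha_\theta(t,y)=\tfrac12(f_v+\theta\cdot f_w)(U^0,\partial_tU^0,\nabla U^0),$$
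$$\Psi_\theta(t,t',y)=\exp\int_{t'}^t\alpha_\theta\big(t'',y+\theta_1(t-t'')\big)\,dt''.$$
Thus $(\partial_t-\theta_1\partial_y)\Psi_\theta=\alpha_\theta\Psi_\theta$. By (2.3),
$$\alpha_\theta=\epsilon A'_\theta(\varphi)+\epsilon^nA_\theta(\varphi)+O(\epsilon^{n+1}),\qquad A_\theta=\sum_{|\ell|_1\le n}A_{\theta,\ell}e^{i\ell\cdot\varphi}.$$
Here $A'_\theta$ vanishes if $p\ge2$, and contains only the harmonics $e^{\pm i\varphi_j}$ if $p=1$. The coefficients are affine in $\theta$, and the expansion can be differentiated in $y$.

By (2.2), $|\ell\cdot\boldsymbol\omega|\ne|\ell\cdot\mathbf k|$ for $\ell\ne0$. We call $\ell$ *spacelike* if $|\ell\cdot\boldsymbol\omega|<|\ell\cdot\mathbf k|$, and we define its *cone* as the set of unit vectors $\theta$ with $\ell\cdot\boldsymbol\omega=\theta_1\,\ell\cdot\mathbf k$. Again by (2.2), non proportional vectors $\ell$ have disjoint cones.

The algebraic heart of the paper is the following lemma, proved in the Appendix.

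**Lemma 4.2.** *One can choose $S$ so that $A_{\theta,\ell}\ne0$ for some spacelike $\ell$ and some $\theta$ on its cone.*

Fix this $S$, and let
$$B_\theta(\varphi)=\sum_{\ell:\ \ell\cdot\boldsymbol\omega=\theta_1\ell\cdot\mathbf k}A_{\theta,\ell}e^{i\ell\cdot\varphi},\qquad\mu_0=\sup_{\theta,\varphi}B_\theta(\varphi).$$
The real function $B$ is not identically zero. If $f$ is reversible, it is odd in $\varphi$ by Lemma 4.1(c), so $\mu_0>0$. For non reversible $f$ it may happen that $B\le0$. One then runs the argument below backward in time, with $-B$ in place of $B$. We thus assume $\mu_0>0$, and we put
$$\mu=\mu_0\epsilon^n,\qquad N=\epsilon^{-n-1/4}.$$

**Lemma 4.3.** *Let $\epsilon$ be small and $0\le t'\le t\le N$. Then $\Psi_\theta(t,t',y)\le e^{\mu(t-t')+1}$ for all $\theta$ and $y$. Moreover, there is a unit vector $\theta_*$, at distance at least $\epsilon^{1/2}$ from $\pm\hat{\mathbf e}$, such that for $|\theta-\theta_*|\le N^{-3}$ the mean value in $y$ satisfies*
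$$\langle\Psi_\theta(t,0,\cdot)\rangle\ge c\,e^{\mu t}/(1+\mu t).$$

**Proof.** Along a ray $t\mapsto y_0-\theta_1t$, the phase $\ell\cdot\varphi$ has speed $\ell\cdot\tilde{\boldsymbol\omega}-\theta_1\ell\cdot\mathbf k$. Since $\omega_{k_j}>k_j$, the term $\epsilon A'_\theta$ contributes $O(\epsilon)$ to $\log\Psi_\theta$. The remainder contributes $O(\epsilon^{n+1}N)$. A harmonic of $\epsilon^nA_\theta$ with speed at least $c\epsilon^{1/2}$ in modulus contributes $O(\epsilon^{n-1/2})$. All these contributions tend to zero.

If $\theta$ is at distance more than $\epsilon^{1/2}$ from every cone, only $\ell=0$ remains. Its coefficient is the mean of $B_\theta$, so it is at most $\mu_0$. Otherwise $\theta$ is within $\epsilon^{1/2}$ of a point $\theta'$ of exactly one cone. The remaining harmonics then add up to $B_{\theta'}(\varphi)+O(\epsilon^{1/2})\le\mu_0+C\epsilon^{1/2}$. Since $\epsilon^{n+1/2}N\to0$, the upper bound follows.

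There are finitely many cones, and $B_\theta=A_{\theta,0}$ away from them. So $\mu_0$ is attained at some $(\theta',\varphi')$.

- If $\theta'$ is on the cone of a primitive vector $\ell$, choose $\theta_*=\theta'+O(\epsilon^2)$ with $\ell\cdot\tilde{\boldsymbol\omega}=(\theta_*)_1\,\ell\cdot\mathbf k$. Choose $y_0$ with $(\ell\cdot\mathbf k)y_0=\ell\cdot\varphi'$. Then $\ell\cdot\varphi$ equals $\ell\cdot\varphi'$ all along the ray.
- If $\theta'$ is on no cone, choose any $\theta_*=\theta'+O(\epsilon^{1/2})$ at distance at least $\epsilon^{1/2}$ from $\pm\hat{\mathbf e}$.

In both cases $\log\Psi_{\theta_*}(t,0,\cdot)\ge\mu t-o(1)$ at the end point of the ray. Moving $\theta$ by $N^{-3}$ changes this by $O(N^{-1})$. Finally $|\partial_y\log\Psi_\theta(t,0,y)|\le C(1+\mu t)$. Hence $\Psi_\theta\ge e^{\mu t-2}$ on an interval of length $c/(1+\mu t)$. ∎

### 4.4 The unstable solution

Fix $R$ with $\epsilon^{R+1}\le N^{-20}$. Let $\lambda\ge N^{14}$ be a fixed power of $1/\epsilon$, to be chosen at the end. Let $\xi_0$ be a point of $\mathbb Z^d$ nearest to $\epsilon^{-1}\lambda\theta_*$. Then $\theta_0=\xi_0/|\xi_0|$ is within $N^{-3}$ of $\theta_*$, and $\operatorname{dist}(\xi_0,\mathbb R\mathbf e)\ge\lambda$.

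Put $\Gamma=\mathbb Z\mathbf e+\mathbb Z\xi_0$ and $\Gamma'=\Gamma\setminus\mathbb Z\mathbf e$. For $\xi\in\Gamma'$, the whole line $\xi+\mathbb R\mathbf e$ is at distance at least $\lambda$ from the origin. We consider the solution with datum
$$z(0)=Z(a^0(0))+\delta e^{i\xi_0\cdot x},\qquad\delta=\epsilon\,\omega_{\xi_0}^{1-s}.$$
It satisfies $\|u[0]\|_s\le C\epsilon$, and its spectrum stays in $\Gamma$. Write $z=Z(a)+z^\perp$, where $z^\perp$ has its spectrum in $\Gamma'$.

**Step 1: the equations.** The part of $f$ that is linear in $z^\perp$ has its spectrum in $\Gamma'$. So $a$ satisfies (4.1) with $\|G\|\le C\|z^\perp\|^2$.

Let $\Theta$ be the Fourier multiplier $\xi/|\xi|$. With coefficients evaluated on $U^0$, put
$$\mathcal A=\tfrac12(f_v+f_w\cdot\Theta),\qquad\mathcal B=\tfrac12(-f_v+f_w\cdot\Theta).$$
On $\Gamma'$ we have $\Lambda^{-1}=O(\lambda^{-1})$ and $\nabla\Lambda^{-1}=i\Theta+O(\lambda^{-1})$. Hence (2.1) gives
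$$\dot z^\perp=(i\Lambda+\mathcal A)z^\perp+\mathcal B\,\overline{z^\perp}+\mathcal E,\qquad\|\mathcal E\|\le C\big(\lambda^{-1}+\|a-a^0\|+\|z^\perp\|\big)\|z^\perp\|.\tag{4.3}$$

The coefficients of $\mathcal B$ and their first derivatives in $t$ and $y$ are bounded in $\ell^1$. In particular $\Lambda\mathcal B\Lambda^{-1}=\mathcal B+O(\lambda^{-1})$ on $\ell^1(\Gamma')$. Set
$$\tilde z=z^\perp+\mathcal B(2i\Lambda)^{-1}\overline{z^\perp}.$$
Applying $\partial_t-i\Lambda$ to the second term gives $-\mathcal B\,\overline{z^\perp}+O(\lambda^{-1}\|z^\perp\|)$. Therefore
$$\dot{\tilde z}=(i\Lambda+\mathcal A)\tilde z+\tilde{\mathcal E},\qquad\|\tilde z-z^\perp\|\le C\lambda^{-1}\|z^\perp\|,\tag{4.4}$$
where $\tilde{\mathcal E}$ obeys the bound in (4.3).

**Step 2: the linear flow.** Let $\mathcal U(t,t')$ be the propagator of $i\Lambda+\mathcal A$ on $\ell^1(\Gamma')$, for $0\le t'\le t\le N$. Define
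$$\mathcal S(t,t')e^{i\xi\cdot x}=e^{i\omega_\xi(t-t')}\Psi_\theta(t,t',y)e^{i\xi\cdot x},\qquad\theta=\xi/|\xi|.$$
The derivatives of $\log\Psi_\theta$ in $y$ are $O(N)$. So Lemma 4.3 gives
$$\sum_k(1+k^2)|\widehat{\Psi_\theta}(k)|\le C\|\Psi_\theta\|_{C^3}\le CN^3e^{\mu(t-t')}.$$
For $k\in\Gamma_0$ we have
$$\omega_{\xi+k\hat{\mathbf e}}=\omega_\xi+\theta_1k+O(k^2/\lambda),\qquad\Theta(\xi+k\hat{\mathbf e})=\theta+O(|k|/\lambda).$$
An operator norm on $\ell^1$ can be computed on the basis vectors. The transport equation for $\Psi_\theta$ therefore gives
$$\|\mathcal S\|\le CN^3e^{\mu(t-t')},\qquad\|(\partial_t-i\Lambda-\mathcal A)\mathcal S\|\le CN^3\lambda^{-1}e^{\mu(t-t')}.$$
By Duhamel's formula, the finite number $M=\sup e^{-\mu(t-t')}\|\mathcal U(t,t')\|$ satisfies $M\le CN^3+CN^4\lambda^{-1}M$. Hence
$$\|\mathcal U\|\le CN^3e^{\mu(t-t')},\qquad\|\mathcal U-\mathcal S\|\le CN^{-7}e^{\mu(t-t')}.\tag{4.5}$$

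**Step 3: the bootstrap.** Define $T$ by $\delta e^{\mu T}=N^{-14}$. Since $s\ge2$, we have $\delta\le\epsilon/\lambda$, so $\epsilon^{-1}\le e^{\mu T}\le\epsilon^{-C}$. Thus $T$ is of order $\epsilon^{-n}\log(1/\epsilon)$, and $T\le N$. Suppose that on an initial subinterval of $[0,T]$
$$\|a-a^0\|\le N^{-10},\qquad\|z^\perp(t)\|\le N^4\delta e^{\mu t}.\tag{4.6}$$
Then $\|z^\perp\|\le N^{-10}$, and $\|E\|\le CN^{-20}$ in (4.1).

Since $\operatorname{Re}\beta_k=0$, we obtain $\sum_k\big||a_k|-|a^0_k|\big|\le CN^{-19}$. The frequencies of the modes in $S$ then differ from $\tilde\omega_j$ by $O(N^{-19})$. A second integration gives $\|a-a^0\|\le CN^{-18}$.

Next, $\|\tilde{\mathcal E}(t)\|\le CN^{-6}\delta e^{\mu t}$. By (4.4), (4.5) and Duhamel's formula,
$$\big\|z^\perp(t)-\delta\,\mathcal S(t,0)e^{i\xi_0\cdot x}\big\|\le CN^{-2}\delta e^{\mu t}.\tag{4.7}$$
In particular $\|z^\perp(t)\|\le CN^3\delta e^{\mu t}$. Both bounds in (4.6) have been improved. So the solution exists on $[0,T]$ and satisfies (4.7) there.

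**Step 4: conclusion.** The coefficient of $e^{i\xi_0\cdot x}$ in $\mathcal S(t,0)e^{i\xi_0\cdot x}$ has modulus $\langle\Psi_{\theta_0}(t,0,\cdot)\rangle$. By Lemma 4.3 and (4.7),
$$|z_{\xi_0}(t)|\ge c\,\delta e^{\mu t}/(1+\mu t)\qquad\text{on }[0,T].$$
It follows that
$$\|u[t]\|_s\ge c\,\epsilon e^{\mu t/2},\qquad\|u[T]\|_\sigma\ge c\,\lambda^{\sigma-1}N^{-15}.$$
Choose $\lambda$ so that the last quantity exceeds $\epsilon^{-K-1}$, and replace $\epsilon$ by $\epsilon/C$. This proves (ii). It also proves (i) when there is no drift, with $r=p_*+1$. Theorem 3.2 is proved. ∎

## 5 Proof of the stability theorem

We construct a functional $\mathcal N$ such that, as long as $\|u[t]\|_s\le2\epsilon$,
$$\mathcal N=(1+o(1))\|u[t]\|_s^2,\qquad|\dot{\mathcal N}|\le C\epsilon^{r+2}.\tag{5.1}$$
The theorem then follows by a continuity argument, with the constant $3/2$ in place of $2$. This leaves room for the change of unknown of Section 2.3. The computations are justified by approximation with smooth data.

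**The case $r=2$.** This is the normal form argument of Shatah [Sh], as in [DS1]. If $|\xi|\le|\xi'|$ and $|\xi''|\le|\xi|+|\xi'|$, then
$$(\omega_\xi+\omega_{\xi'})^2-\omega_{\xi''}^2\ge2(\omega_\xi-|\xi|)\omega_{\xi'}\ge m\,\omega_{\xi'}/\omega_\xi.$$
It follows that all the divisors $\omega_{\xi\pm\xi'}\pm\omega_\xi\pm\omega_{\xi'}$ are at least $c/\min(\omega_\xi,\omega_{\xi'})$ in modulus. The quadratic part of (2.1) has bounded coefficients. So for $s>d/2+2$ there is a bounded quadratic map $\mathcal Q$ on $H^{s-1}$ such that $z+\mathcal Q(z)$ solves the linear equation up to cubic terms. We take $\mathcal N=4\|\Lambda^{s-1}(z+\mathcal Q(z))\|_{L^2}^2$.

**The case $3\le r\le p$.** Assume (2.3). Put
$$\psi=\sqrt2\,\Lambda^{-1/2}z,\qquad s'=s-\tfrac12,\qquad|\psi|^2=\sum\omega_\xi^{2s'}|\psi_\xi|^2=\tfrac12\|u[t]\|_s^2.$$
The equation becomes $\dot\psi=X_H(\psi)+O(|\psi|^{r+1})$, where $X_H=i\nabla_{\bar\psi}H$ and
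$$H=H_2+P,\qquad H_2=\sum\omega_\xi|\psi_\xi|^2,\qquad P=-\int_{\mathbb T^d}\int_0^uh.$$

The polynomial $P$ is a sum of monomials $\psi_{\xi_1}^{\sigma_1}\cdots\psi_{\xi_j}^{\sigma_j}$, where $\psi^+=\psi$, $\psi^-=\bar\psi$ and $\sum\sigma_i\xi_i=0$. Its coefficients are bounded. This class of polynomials is stable under Poisson brackets, because the contracted index is determined by the others. For $s'>d/2$, Young's inequality bounds the vector field of an element of degree $j$ by $C|\psi|^{j-1}$ times the supremum of its coefficients.

Let $M=2r$ and $\gamma=\epsilon^{1/2}$. Call a monomial *almost resonant* if $|\sum\sigma_i\omega_{\xi_i}|\le\gamma$. We remove the other monomials of degrees $3,\dots,M$ by successive Lie transforms, as in [BG].

By induction, the terms of degree $j$ have coefficients $O(\gamma^{3-j})$, and the generator of degree $j$ has coefficients $O(\gamma^{2-j})$. Indeed, this form of the bounds is preserved by brackets with the generators, and the bracket of a generator with $H_2$ has the same form. On the ball of radius $3\epsilon$ the Lie series are therefore expansions in $\epsilon/\gamma$. We obtain a new variable $\phi=\psi+O(\epsilon^{3/2})$, through a map with bounded differential, such that
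$$\dot\phi=X_{H_2+P_3+\dots+P_M}(\phi)+O(\epsilon^{r+1}).\tag{5.2}$$
Here $P_j$ is a sum of almost resonant monomials of degree $j$ with coefficients $O(\gamma^{3-j})$. We have used that the remainder of the normal form is $O(\gamma^{2-M}\epsilon^M)=O(\epsilon^{r+1})$.

Let $L$ be large and $L_1=L^{B(d+2)+3}$, where $B$ is given by the lemma below. Let $\mathcal O$ be the set of sums of at most $M$ terms $\pm\omega_\eta$ with $|\eta|\le L$. Two distinct points $\xi,\xi'\in\mathbb Z^d$ are *linked* if
$$|\xi|,|\xi'|>L_1,\qquad|\xi'-\xi|\le ML,\qquad\operatorname{dist}(\omega_{\xi'}-\omega_\xi,\mathcal O)\le\gamma.$$
A *cluster* is a connected component for this relation. The last technical lemma is also proved in the Appendix.

**Lemma 5.1.** *There is $B=B(d,M,m)\ge1$ with the following property. If $L$ is large and $\gamma\le L_1^{-1}$, then $|\log(\omega_{\xi'}/\omega_\xi)|\le L^{-1}$ whenever $\xi$ and $\xi'$ lie in the same cluster.*

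Take $L=\epsilon^{-\kappa}$, with $\kappa>0$ small and independent of $s$. We require that $\gamma\le L_1^{-1}$, and that every almost resonant monomial of degree at most $M$ with all $|\xi_i|\le2L_1$ satisfies $\sum\sigma_i\omega_{\xi_i}=0$. This is possible by Lemma 2.1.

Choose one point in each cluster, and let $\mathsf w_\xi$ be the value of $\omega^{2s'}$ at the point chosen in the cluster of $\xi$. Define
$$\mathcal N=2\sum\mathsf w_\xi|\phi_\xi|^2.$$
Lemma 5.1 gives the first part of (5.1). Taking the bracket with $\mathcal N$ multiplies a monomial by a constant times $\Sigma=\sum\sigma_i\mathsf w_{\xi_i}$.

Consider an almost resonant monomial with $|\xi_1|\ge|\xi_2|\ge\cdots$. We claim that, for $s'>d$,
$$|\Sigma|\le CL^{d-s'}\,\omega_{\xi_1}^{s'}\omega_{\xi_2}^{s'}\omega_{\xi_3}^{s'-d}.\tag{5.3}$$

- If $|\xi_3|>L$, this follows from $|\xi_1|\le M|\xi_2|$.
- If $|\xi_3|\le L$ and $|\xi_2|\le L_1$, then $|\xi_1|\le2L_1$ and the monomial is exactly resonant. By (2.2), each modulus occurs as often with the sign $+$ as with the sign $-$. In particular $|\xi_1|\le L_1$, so all the weights equal $\omega_{\xi_i}^{2s'}$ and $\Sigma=0$.
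- If $|\xi_3|\le L$ and $|\xi_2|>L_1$, then $\sigma_1=-\sigma_2$, and $\xi_1,\xi_2$ are equal or linked. Their weights cancel, so $|\Sigma|\le CL^{2s'}$. This implies (5.3), since $L_1\ge L^2$.

By (5.2), (5.3) and Young's inequality,
$$|\dot{\mathcal N}|\le CL^{d-s'}\sum_{j=3}^M\gamma^{3-j}\epsilon^j+C\epsilon^{r+2}.$$
This gives (5.1) as soon as $\kappa(s'-d)\ge r$. ∎

## 6 Appendix: proof of three technical lemmas

**Proof of Lemma 4.1.** Give $b_k$ the frequency $(\omega_k,k)$ and $\bar b_k$ the opposite frequency, and extend this additively to monomials. To a monomial of frequency $(\Omega,\kappa)$ attach the divisor $\mathcal D=m+\kappa^2-\Omega^2$. Thus $\mathcal D=0$ means $\Omega=\pm\omega_\kappa$. In an admissible monomial, the factor built on $S$ has frequency $(\ell\cdot\boldsymbol\omega,\ell\cdot\mathbf k)$, with $\ell$ in a finite subset of $\mathbb Z^n$. Let $\mathbf 1_j$ denote the basis vectors of $\mathbb Z^n$.

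We first check that $\mathcal D=0$ only for resonant monomials. If there is no normal variable, (2.2) forces $\ell=\pm\mathbf 1_j$. Otherwise we may assume, after conjugation, that the normal variable is $b_k$.

- If $|k|\notin S$, (2.2) forces $\ell=0$.
- If $k=-k_j$, it forces $\ell+\mathbf 1_j=\pm\mathbf 1_{j'}$ and $|\kappa|=k_{j'}$ for some $j'$. But then $\kappa=\pm k_{j'}-2k_j$. So the sign is $+$ and $j'=j$, which again means $\ell=0$.

For $\ell\ne0$ we also have
$$\mathcal D/\omega_k\longrightarrow2(\pm\ell\cdot\mathbf k-\ell\cdot\boldsymbol\omega)\ne0\qquad\text{as }k\to\pm\infty.$$
Hence $c\,\omega_k\le|\mathcal D|\le C\omega_k$ for the non resonant admissible monomials containing $b_k$.

We now argue by induction on the degree. In the equation, the coefficient of a non resonant monomial is $\mathcal D$ times its coefficient in $U$, plus terms already determined. The coefficient of $I^\gamma b_k$ is $2i$ times the coefficient of $I^\gamma$ in $\beta_k$, plus terms already determined. This gives existence and uniqueness.

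The terms already determined are of two kinds, and their number is bounded uniformly in $k$. Those coming from $F$ are products of coefficients of $U$, $D_tU$ and $D_yU$. Those coming from $D_t^2U$ are products of a coefficient of $U$, at most one frequency, and coefficients of the $\beta$'s. By induction all of them are $O(1)$, which proves (a).

The recursion divides only by the numbers $\mathcal D$ and $\omega_k$. For a fixed normal $k$, it is the recursion for $n+1$ waves, taken modulo terms at least quadratic in the last wave. This proves (b).

If $F$ is even in $(v,w)$, an induction shows that $U$ has real coefficients and that $D_tU$, $D_yU$ have imaginary ones. The terms already determined are then real, which proves (c). ∎

**Proof of Lemma 4.2.** Take $\ell\in\{\pm1\}^n$. Denote by $[\,\cdot\,]_\ell$ the coefficient of the monomial $\prod_jb_{k_j}^{\ell_j}$, where $b^{-1}$ stands for $\bar b$. Evaluate $F_v$ and $F_w$ at $(U,D_tU,D_yU)$. Then
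$$[D_yF_v+D_tF_w]_\ell=i\big(\ell\cdot\mathbf k\,[F_v]_\ell+\ell\cdot\boldsymbol\omega\,[F_w]_\ell\big)=\Phi(\ell_1\tau_1,\dots,\ell_n\tau_n)\prod_j\omega_{k_j}^{-1},$$
where $\Phi$ is a rational function independent of $\ell$ and $S$.

Suppose first that $\Phi\not\equiv0$. Take $\ell=(-1,1,\dots,1)$. By (G), choose $k_1\ll\dots\ll k_n$ so that the coefficient above is not zero. Then
$$(\ell\cdot\boldsymbol\omega)^2-(\ell\cdot\mathbf k)^2=m\Big(\sum\ell_j\tau_j\Big)\Big(\sum\ell_j/\tau_j\Big)<0,$$
so $\ell$ is spacelike. Since $d\ge2$, its cone contains two unit vectors $\theta^\pm=\theta_1\hat{\mathbf e}\pm\theta^\perp$ with $\theta^\perp\perp\mathbf e$. They satisfy
$$A_{\theta^+,\ell}+A_{\theta^-,\ell}=[F_v]_\ell+\theta_1[F_w]_\ell\ne0,$$
which is the assertion of the lemma. It remains to prove that $\Phi\not\equiv0$.

*The case $p\ge2$.* By (2.3), only $F^{(p+1)}$ and the linear part of $U$ contribute. Write $F$ for $F^{(p+1)}$. Eliminating $u_{tt}$ by the linear equation turns $\partial_yF_v+\partial_tF_w$ into
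$$\mathcal F=wF_{uv}+vF_{uw}+(2u_{yy}-mu)F_{vw}+u_{ty}(F_{vv}+F_{ww}).$$
This is a homogeneous polynomial of degree $p$ in $(u,v,w,u_{ty},u_{yy})$. Up to a constant factor, $\Phi$ is its polarization evaluated on $p$ vectors of the form
$$(1,\ i\Omega,\ i\kappa,\ -\Omega\kappa,\ -\kappa^2),\qquad\Omega\pm\kappa=\sqrt m\,\tau^{\pm1}.$$
The five components are linearly independent Laurent polynomials in $\tau$, so these vectors span $\mathbb C^5$.

If $\Phi\equiv0$, it follows that $\mathcal F=0$. Then $F_{vw}=0$ and $F_{vv}+F_{ww}=0$, so
$$F=g(u)(v^2-w^2)+g_1(u)v+g_2(u)w+h(u).$$
The remaining terms of $\mathcal F$ give $g_1'w+g_2'v=0$. By homogeneity $g_1=g_2=0$, which contradicts the choice of $\mathbf e$.

*The case $p=1$.* Here $n=2$. Write
$$F^{(2)}=c_0u^2+c_1(v^2-w^2)+\sum_\pm\big(c'_\pm u(v\pm w)+c''_\pm(v\pm w)^2\big),$$
where the four numbers $c'_\pm,c''_\pm$ are not all zero. We have
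$$\Phi=\frac{\Phi_1\Phi_2}{\mathcal D}+\Phi_3,\qquad\mathcal D=m-m(\tau_1+\tau_2)(\tau_1^{-1}+\tau_2^{-1}).$$
The $\Phi_j$ are Laurent polynomials with the following origins.

- $\Phi_1$ is the symbol, at the total frequency, of the linear operator $u\mapsto\partial_yF^{(2)}_v+\partial_tF^{(2)}_w$.
- $\Phi_2$ is the coefficient of the product of the two waves in $F^{(2)}$.
- $\Phi_3$ comes from $F^{(3)}$.

Restrict to the complex curve $\tau_1=\tau e^{i\pi/3}$, $\tau_2=\tau e^{-i\pi/3}$, on which $\mathcal D=0$. With $X=i\sqrt m\,\tau$ and $Y=i\sqrt m/\tau$, we find
$$\Phi_1=c'_+X+2c''_+X^2-c'_-Y-2c''_-Y^2,$$
$$\Phi_2=2c_0+mc_1+c'_+X+2c''_+X^2+c'_-Y+2c''_-Y^2.$$
Both are nonzero Laurent polynomials in $\tau$. So $\mathcal D\Phi$ does not vanish identically on this curve, and $\Phi\not\equiv0$. ∎

**Proof of Lemma 5.1.** The exponents $C$ below depend only on $d$, $M$ and $m$, and $B$ is chosen much larger than all of them. Put
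$$V(\xi)=\xi/\omega_\xi,\qquad\varrho(\xi,\xi')=|V(\xi)-V(\xi')|+|\log(\omega_\xi/\omega_{\xi'})|,\qquad\delta_j=L^{-B(d+2-j)}$$
for $0\le j\le d+1$. The function $\varrho$ satisfies the triangle inequality.

Consider pairs $(\eta,\Omega)$ with $\eta\in\mathbb Z^d$, $|\eta|\le ML$ and $\Omega\in\mathcal O$. Such a pair is *$\delta$-active* at $\xi$ if $|\eta\cdot V(\xi)-\Omega|\le\delta$. If $\xi$ and $\xi'$ are linked, Taylor's formula shows that $\varrho(\xi,\xi')\le\delta_0$ and that some pair $(\xi'-\xi,\Omega)$ is $\delta_0$-active at $\xi$. We call $\xi$ *$j$-resonant* if it has $j$ pairs that are $\delta_j$-active and have linearly independent vectors $\eta$.

*Geometry of one resonance.* Let $1\le j\le d$, and let $\xi_*$ be $j$-resonant but not $(j+1)$-resonant. Let $(\eta_i,\Omega_i)_{i\le j}$ be corresponding pairs. Let $W$ be the span of the $\eta_i$, let $\Pi$ be the orthogonal projection onto $W$, and let $V_0\in W$ solve $\eta_i\cdot V_0=\Omega_i$. By Cramer's rule, $|\Pi V(\xi_*)-V_0|\le L^C\delta_j$. Moreover,
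$$V_0=\sum_A\sqrt{A+m}\;V_A,$$
with a bounded number of rational vectors $V_A$, whose numerators and common denominator are at most $L^C$.

We have $|V_0|\ne1$. Otherwise (2.2) would give $\sum(A+m)|V_A|^2=1$. The coefficient of $m$ would then force all the $V_A$ to vanish, which is absurd. Lemma 2.1 and $|\Pi V(\xi_*)|<1$ now give
$$1-|V_0|^2\ge L^{-C}.\tag{6.1}$$

Let $(\eta,\Omega)$ be $\delta_{j+1}$-active at $\xi_*$. Then $\eta\in W$, because $\xi_*$ is not $(j+1)$-resonant. Also $|\eta\cdot V_0-\Omega|\le2L^{-B}$, so $\eta\cdot V_0=\Omega$ by Lemma 2.1.

Now let $\xi\in\xi_*+W$ be $j$-resonant, with $\varrho(\xi,\xi_*)\le L^{-2}\delta_{j+1}$. Its $j$ pairs are $\delta_{j+1}$-active at $\xi_*$, so they define the same $W$ and the same $V_0$. Thus $|\Pi V(\xi)-V_0|\le L^C\delta_j$. We have the identity
$$\omega_\xi^2\big(1-|\Pi V(\xi)|^2\big)=m+|\xi-\Pi\xi|^2,$$
whose right side is the same for $\xi$ and $\xi_*$. By (6.1), $\omega_\xi/\omega_{\xi_*}=1+O(L^C\delta_j)$. Since $V(\xi)-\Pi V(\xi)=(\xi_*-\Pi\xi_*)/\omega_\xi$, we conclude that
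$$\varrho(\xi,\xi_*)\le L^{C_0}\delta_j,\tag{6.2}$$
with $C_0$ independent of $B$.

*Induction.* Put $d_j=L^{C_0+1}\delta_j$. We claim that a finite chain of linked points, none of which is $i$-resonant for any $i>j$, has $\varrho$-diameter at most $d_j$.

For $j=0$ the chain is a single point, since a linked point is $1$-resonant. Let $j\ge1$. If no point of the chain is $j$-resonant, the claim for $j-1$ applies. Otherwise, start from a $j$-resonant point $\xi_*$ and follow the chain in either direction. Suppose that all the points before a point $\xi$ are within $d_j/2$ of $\xi_*$.

All the steps up to $\xi$ then give pairs that are $\delta_{j+1}$-active at $\xi_*$, so these steps lie in $W$. Let $\xi'$ be the last $j$-resonant point up to and including $\xi$. It lies in $\xi_*+W$ and within $d_j\le L^{-2}\delta_{j+1}$ of $\xi_*$, so it satisfies (6.2). The claim for $j-1$ applies to the points after $\xi'$. Therefore
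$$\varrho(\xi,\xi_*)\le L^{C_0}\delta_j+\delta_0+d_{j-1}\le d_j/2.$$
So the whole chain stays within $d_j/2$ of $\xi_*$, and the claim follows.

No point is $(d+1)$-resonant, and $d_d\le L^{-1}$. The case $j=d$ proves the lemma. ∎
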